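\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbf{E}}
\newcommand{\vbl}{\mathsf{vbl}}
\newcommand{\nrm}[1]{\lVert #1\rVert}
\newcommand{\err}{\mathrm{err}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Walk}{\textnormal{\textsf{Walk}}}
\newcommand{\Est}{\textnormal{\textsf{Estimate}}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\emptyset}{\varnothing}

\title[Sampling up to Shearer's Bound]{Sampling Read-Twice Constraint Satisfaction Solutions up to Shearer's Bound}
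\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exact computational threshold of the sampling Lov\'asz local lemma for read-twice constraint satisfaction problems, in which every variable occurs in at most two constraints. This class contains all instances with a triangle-free dependency graph. Let $D$ be the dependency degree and $p$ the largest violation probability. For arbitrary domains and constraints, we sample and approximately count solutions in fully polynomial time whenever
\[
p\le (D-1)^{D-1}/D^D,
\]
which is Shearer's bound for the existence of a solution. For every $D\ge3$ and every larger $p$, both problems are NP-hard. Earlier algorithms for arbitrary constraints require $pD^2\lesssim1$, a condition that is necessary when variables may occur many times.

The proof runs the induction of the local lemma on $L^2$ norms, which we call \emph{boundary norms}, in place of probabilities. It also gives a sharp zero-free region for complex tensor networks, independent of the bond dimension.
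\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Lov\'asz local lemma (LLL)~\cite{EL75} shows that a constraint satisfaction problem (CSP) has a solution if its constraints are rarely violated and sparsely dependent. Suppose that a random assignment violates each constraint with probability at most $p$, and that each constraint shares variables with at most $D\ge2$ others. Shearer~\cite{She85} proved that the threshold for guaranteeing a solution from such dependency information is
\begin{equation}\label{eq:pD}
p^*(D)\triangleq\frac{(D-1)^{D-1}}{D^D}\sim\frac1{\mathrm eD}.
\end{equation}
The Moser--Tardos algorithm finds a solution efficiently below this threshold~\cite{MT10,KS11}.

The \emph{sampling LLL} asks for a random solution. Guo, Jerrum and Liu~\cite{GJL19} reached Shearer's bound for \emph{extremal} instances, where two dependent constraints are never violated together. Without this assumption, progress began with Moitra's work on CNF formulas~\cite{Moi19}. Feng, He and Yin~\cite{FHY21} handled atomic constraints over arbitrary domains when $pD^{350}\lesssim1$. They posed as a central open problem the task of finding a ``Shearer's bound'' for sampling, that is, a tight condition for tractability.

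After a sequence of improvements, including \cite{JPV21,HWY22,WY24}, Liu, Wang, Yin, Zhang and Zhou~\cite{LWYZZ26} obtained counting and sampling algorithms for arbitrary constraints when $4\mathrm ep(D+1)^2\le1$. Concurrent samplers and asymmetric versions are due to Achlioptas~\cite{Ach26} and to Jain, Mizgerd and Pham~\cite{JMP26}. In terms of $p$ and $D$ alone, this condition is optimal up to a constant factor~\cite{BGGGS19}.

Thus a factor of order $D$ separates searching from sampling in the worst case. However, in the hard instances each variable occurs in $\Theta(D)$ constraints, so their dependency graphs contain large cliques. The algorithms, on the other hand, pay for all constraints within distance two, whether or not there are cliques. This leaves open whether the second factor of $D$ is a cost of sampling on sparse dependency graphs, and whether Shearer's bound can be reached without restricting the constraints.

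\subsection{Our results}
We work in the variable framework. There are $n$ independent random variables with arbitrary distributions on finite domains, and $m$ constraints, each an arbitrary predicate of some of the variables. The \textbf{LLL-distribution} $\mu$ is the law of the variables conditioned on all constraints being satisfied. Algorithms access the instance by drawing variables and evaluating constraints.

An instance is \textbf{read-twice} if each variable occurs in at most two constraints. Three constraints with a common variable form a triangle, so \emph{every instance with a triangle-free dependency graph is read-twice}. So is every problem that labels the edges of a graph subject to a constraint at each vertex. Such problems are also known as Holant problems.

\begin{theorem}\label{thm:main}
There is an algorithm with the following guarantee. Given $\epsilon\in(0,1)$, an integer $D\ge2$, and a read-twice instance with dependency degree at most $D$ and violation probabilities at most $p^*(D)$, it outputs an assignment whose distribution is $\epsilon$-close to $\mu$ in total variation distance. Its running time is polynomial in $n$, $m$, $D$ and $1/\epsilon$.
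\end{theorem}

The degree of the polynomial is an absolute constant, and the theorem holds at the threshold itself. The threshold is exact for every $D\ge 3$.

\begin{theorem}\label{thm:hard}
For every $D\ge3$ and $p>p^*(D)$ there is an integer $q$ for which the following problem is NP-hard: decide the satisfiability of an instance with uniform variables on $[q]$, violation probabilities at most $p$, and a bipartite dependency graph of maximum degree at most $D$. In particular, unless $\mathrm{NP}=\mathrm{RP}$, these instances have no FPRAS, and the satisfiable ones have no polynomial-time approximate sampler.
\end{theorem}

Together, the two theorems solve the problem of~\cite{FHY21} for triangle-free dependency graphs of any given maximum degree: existence, search, counting and sampling all have the threshold $p^*(D)$. By~\cite{BGGGS19}, Theorem~\ref{thm:main} cannot hold without some bound on the number of occurrences of a variable, unless $\mathrm{NP}=\mathrm{RP}$.

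The sampler also works under the usual asymmetric LLL condition. Let $\Gamma(c)$ be the set of neighbors of a constraint $c$ in the dependency graph.

\begin{theorem}\label{thm:asym}
Suppose that a read-twice instance is given with $\delta\in(0,1]$ and numbers $x_c\in(0,1)$ such that the violation probability of each constraint $c$ is at most a number $p_c$ satisfying
\begin{equation}\label{eq:asym}
(1+\delta)\,p_c\le x_c\prod_{b\in\Gamma(c)}(1-x_b).
\end{equation}
Then $\mu$ can be sampled within total variation distance $\epsilon$ in time polynomial in $n$, $m$, $1/\delta$ and $1/\epsilon$.
\end{theorem}

For comparison, the criterion of~\cite{JMP26} applies to all instances, but its product ranges over all constraints within distance two of $c$, and it has an additional small constant factor.

\subsection{Implications to approximate counting}
Let $Z$ be the probability that all constraints are satisfied. The Markov chain behind our sampler also estimates $Z$.

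\begin{theorem}\label{thm:count}
Under the hypotheses of Theorem~\ref{thm:main} or Theorem~\ref{thm:asym}, and in time polynomial in the same parameters, a randomized algorithm outputs $\widehat Z$ such that $\widehat Z\in(1\pm\epsilon)Z$ with probability at least $3/4$.
\end{theorem}

Our basic inequality uses only the second moment of the indicator of a bad event. We may therefore replace the indicators by complex functions. This gives a local lemma for tensor networks, as well as a deterministic counting algorithm.

\begin{theorem}\label{thm:complex}
Let $g_1,\dots,g_m$ be complex functions of independent finite random variables, with each variable in the scope of at most two functions. Let the dependency degree be at most $D\ge2$, and let $\E|g_c|^2\le p_c$. If $p_c\le p^*(D)$ for all $c$, or if~\eqref{eq:asym} holds, then
\[
\E\Big[\prod_{c=1}^m(1-g_c)\Big]\ne0 .
\]
If $(1+\delta)p_c\le p^*(D)$ for all $c$, or if~\eqref{eq:asym} holds, where $\delta\in(0,1]$, then this expectation can be computed deterministically to relative error $\epsilon$ in time $\mathrm{poly}(n)\cdot(2m/(\delta\epsilon))^{O(k\log q/\delta)}$. Here $k$ bounds the scope sizes and $q\ge 2$ bounds the domain sizes.
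\end{theorem}

For $D\ge3$ the constant $p^*(D)$ is again optimal, since the proof of Theorem~\ref{thm:hard} produces unsatisfiable instances above it. The closest earlier result is that of Regts~\cite{Reg18}, whose zero-free region requires every entry of every tensor to be within $O(1/D)$ of $1$. Theorem~\ref{thm:complex} allows a root-mean-square distance of about $1/\sqrt{\mathrm eD}$. Biased random tensor networks are studied in~\cite{JCSH24}, and a Frobenius-norm condition for projected entangled pair states of degree four appears in~\cite{PEPS26}.

\subsection{Technique overview}
The classical proof of the LLL shows by induction that deleting a constraint multiplies a probability by at most $1/(1-s)$, where
\begin{equation}\label{eq:sym-rec}
s=\frac{p}{(1-s)^{D-1}} .
\end{equation}
This equation has a solution in $(0,1)$ exactly when $0<p\le p^*(D)$. The argument gives one-sided bounds and relies on positivity. Sampling requires control of differences between distributions, which are signed.

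We find the same recursion in Hilbert space. Delete some constraints, and let $u$ be the indicator that the remaining ones are satisfied. For a set $L$ of variables of the deleted constraints, consider the \emph{boundary norm} $\nrm u_L$, the $L^2$ norm of $\E[u\mid X_L]$. We show that adding to $L$ the variables on one more edge of the dependency graph multiplies $\nrm u_L^2$ by at most $1/(1-s)$.

There are two steps. Let $b$ be the remaining constraint on that edge. By Cauchy--Schwarz and induction on the other $D-1$ edges of $b$, deleting $b$ turns the conditional expectation through an angle $\vartheta$ with $\sin^2\vartheta\le p/(1-s)^{D-1}$. After the deletion nothing depends on the new edge, so exposing it costs at most $1/\cos^2\vartheta$. This is~\eqref{eq:sym-rec} with $s=\sin^2\vartheta$. The read-twice assumption keeps the constraint $b$ from sharing an exposed variable with another remaining constraint. As a result the estimate is uniform in $L$, and cycles cause no loss. No variable is ever fixed to a value, and positivity is never used.

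The constraints deleted in this induction form a self-avoiding path. This suggests a Markov chain that inserts the constraints one at a time, and may temporarily suspend the constraints along such a path. When we repeat the induction with a test function attached, the error terms are the terms of the Dirichlet form of this chain. The resulting inequality shows that the chain, started from the empty assignment, produces an almost correct sample in polynomial time.

The algorithm uses several known ideas. Walks on partial solutions go back to Sinclair and Jerrum~\cite{SJ89}. The ladder of subformulas is a form of simulated tempering~\cite{MP92}, with weights learned as in~\cite{JSV04}. Constraints are inserted one at a time in~\cite{WY24,LWYZZ26}. Jain, Mizgerd and Pham~\cite{JMP26} analyze an insertion by bounding a difference of expectations by a Dirichlet form and then applying the spectral theorem, and we follow that strategy. Their bound comes from the $2$-tree expansion of~\cite{LWYZZ26}. Our new ingredient is the boundary norm inequality that replaces it.

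\subsection{Open problems}
Our method does not cover variables that occur three or more times. In particular, it does not improve the known bounds for $k$-CNF formulas or hypergraph colorings of large degree. We conjecture that if each variable occurs at most $\Delta$ times, then sampling is tractable whenever $p(D+\Delta^2)$ is below an absolute constant.

Our most general criterion, Condition~\ref{cond:tree}, is Shearer's condition on the tree of non-backtracking walks. For a particular graph with short cycles, Shearer's region can be larger. We do not know whether read-twice instances can be sampled in all of it.

Finally, our running time is a large polynomial. It would be interesting to have an exact or near-linear time sampler in this regime.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:norms} introduces boundary norms, and Section~\ref{sec:alg} gives the algorithm. Section~\ref{sec:main} derives the algorithmic results from lemmas proved in Sections~\ref{sec:weights}--\ref{sec:conv}. Theorem~\ref{thm:hard} is proved in Section~\ref{sec:hard}.

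\section{Models and preliminaries}\label{sec:prelim}

\subsection{Read-twice CSP formulas}
Let $V$ be a set of $n$ variables, and let $X=(X_v)_{v\in V}$ have a product distribution $\pi$ with full support on finite domains. The symbol $\E$ always denotes expectation under $\pi$. For a partial assignment $x$, we write $\pi(x)$ for its probability.

The constraints are numbered by $[m]=\{1,\dots,m\}$. Constraint $c$ has a scope $\vbl(c)\subseteq V$, and $f_c$ is the indicator that $c$ is violated. We are given numbers $p_c>0$ with $\E f_c\le p_c$. For $a\ne b$ put $V_{ab}\triangleq\vbl(a)\cap\vbl(b)$. The constraints $a$ and $b$ are adjacent in the dependency graph if $V_{ab}\ne\emptyset$, and $D\ge 2$ is an upper bound on the degrees. All formulas are read-twice, so a variable of $V_{ab}$ occurs in $a$ and $b$ only.

For $R\subseteq[m]$ let
\[
\vbl(R)\triangleq\bigcup_{c\in R}\vbl(c),\qquad F_R\triangleq\prod_{c\in R}(1-f_c),\qquad Z(R)\triangleq\E F_R .
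\]
Write $Z_t\triangleq Z([t])$, so that $Z_0=1$ and $Z_m=Z$. Let $\mu_t$ be the law of $X_{\vbl([t])}$ conditioned on $F_{[t]}=1$.

The scopes are given explicitly. Drawing a variable, evaluating a constraint, performing an arithmetic operation and tossing a coin of given bias each cost one unit. Remark~\ref{rem:round} shows that no long numbers are needed.

\subsection{Lov\'asz local lemma on trees}
For $\lambda\ge0$, $b\in[m]$ and $a\in\Gamma(b)\cup\{\bot\}$, define
\begin{equation}\label{eq:rec}
r^{(0)}_{b\to a}(\lambda)\triangleq0,\qquad
r^{(j)}_{b\to a}(\lambda)\triangleq\lambda p_b\prod_{c\in\Gamma(b)\setminus\{a\}}\frac1{1-r^{(j-1)}_{c\to b}(\lambda)} .
\end{equation}
This is the standard recursion for Shearer's condition on a tree~\cite{She85,SS05}, applied to the tree of non-backtracking walks. The symbol $\bot$ means that $b$ is the root.

\begin{condition}[tree criterion with slack $\delta$]\label{cond:tree}
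The parameter $\delta\in(0,1]$ is such that $r^{(j)}_{b\to a}(1+\delta)<1$ for all $j\le m$, all $b\in[m]$ and all $a\in\Gamma(b)\cup\{\bot\}$.
\end{condition}

\begin{proposition}\label{prop:tree}
Let $\delta\in(0,1]$. Condition~\ref{cond:tree} holds with slack $\delta$ in each of the following cases:
\begin{enumerate}
\item inequality~\eqref{eq:asym} holds for all $c$;
\item $p_c\le p^*(D)$ for all $c$, and $\delta=1/(4m^2)$;
\item $(1+\delta)p_c\le p^*(D)$ for all $c$.
\end{enumerate}
\end{proposition}

The proof is given in Section~\ref{sec:weights}.

\subsection{Markov chains and Dirichlet forms}
Let $P$ be a Markov chain on a finite set, reversible with respect to a positive distribution $\omega$. Its Dirichlet form is
\[
\cE(h)\triangleq\frac12\sum_{v,v'}\omega(v)P(v,v')\big(h(v)-h(v')\big)^2=\langle h,(I-P)h\rangle_\omega .
\]
The chain is \emph{lazy} if $P(v,v)\ge1/2$ for all $v$. We use one standard consequence of the spectral theorem; see~\cite[Chapter~12]{LP17} for background.

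\begin{lemma}\label{lem:spectral}
Let $P$ be lazy and reversible, let $o$ be a state, and let $\tau\ge1$. The density $\psi(v)=P^\tau(o,v)/\omega(v)$ satisfies $\psi(o)\ge1$ and $\cE(\psi)\le1/(2\tau\,\omega(o))$.
\end{lemma}
\begin{proof}
Take an orthonormal eigenbasis $(\varphi_j)$ of $L^2(\omega)$ containing the constant function $1$. The eigenvalues $\nu_j$ lie in $[0,1]$. We have $\psi=\sum_j\nu_j^\tau\varphi_j(o)\varphi_j$ and $\sum_j\varphi_j(o)^2=1/\omega(o)$. Hence $\psi(o)\ge1$ and $\cE(\psi)=\sum_j(1-\nu_j)\nu_j^{2\tau}\varphi_j(o)^2$. Finally, $(1-\nu)\nu^{2\tau}\le1/(2\tau)$ on $[0,1]$.
\end{proof}

\section{Boundary norms}\label{sec:norms}

\begin{definition}[boundary norm]
A set $L\subseteq V$ is a \emph{boundary} for $R\subseteq[m]$ if every variable of $L$ occurs in at most one constraint of $R$. For a complex function $u$ of $X$, write $\E_Lu\triangleq\E[u\mid X_L]$ and
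\[
\nrm u_L\triangleq\big(\E\,|\E_Lu|^2\big)^{1/2}.
\]
\end{definition}

This is a seminorm, and $\nrm u_\emptyset=|\E u|$. Since $\E_L$ is an orthogonal projection, for $L\subseteq L'$ we have
\begin{equation}\label{eq:pyth}
\nrm u_{L'}^2-\nrm u_L^2=\E\,|\E_{L'}u-\E_Lu|^2 .
\end{equation}
If $u$ does not depend on the variables of $L'\setminus L$, then $\E_{L'}u=\E_Lu$ by independence.

The next two lemmas are the two steps described in the overview.

\begin{lemma}[deleting a constraint]\label{lem:delete}
Let $L$ be a boundary for $R$, and let $b\in R$. If $g$ depends only on $\vbl(b)$ and $u$ depends only on $\vbl(R\setminus\{b\})$, then
\[
\nrm{gu}_L^2\le\E|g|^2\cdot\nrm u_{L\cup\vbl(b)}^2 .
\]
\end{lemma}
\begin{proof}
Partition $L\cup\vbl(b)$ into $I=L\cap\vbl(b)$, $J=\vbl(b)\setminus L$ and $M=L\setminus\vbl(b)$. A variable of $I$ occurs in $b$, and hence in no other constraint of $R$. So $u$ does not depend on $X_I$, and $\varphi=\E_{L\cup\vbl(b)}u$ is a function of $(X_J,X_M)$. By Cauchy--Schwarz,
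\[
|\E_L(gu)|^2=\Big|\sum_{x_J}\pi(x_J)\,g(X_I,x_J)\,\varphi(x_J,X_M)\Big|^2
\le\E\big[|g|^2\bigm|X_I\big]\cdot\E\big[|\varphi|^2\bigm|X_M\big].
\]
The two factors on the right are independent. Taking expectations proves the lemma.
\end{proof}

\begin{lemma}[exposing variables]\label{lem:expose}
Let $L\subseteq L'$, $0<s<1$ and $\eta\ge0$. Suppose that $u'$ does not depend on the variables of $L'\setminus L$, and that $\nrm{u-u'}_{L'}^2\le s\nrm{u'}_L^2+\eta$. Then
\[
\nrm u_{L'}^2\le\frac{\nrm u_L^2}{1-s}+\eta .
\]
\end{lemma}
\begin{proof}
Let $v=u-u'$. Since $\E_{L'}u'=\E_Lu'$, equation~\eqref{eq:pyth} gives
\[
\nrm u_{L'}^2-\nrm u_L^2=\nrm v_{L'}^2-\nrm v_L^2\le s\nrm{u'}_L^2-\nrm v_L^2+\eta .
\]
Moreover $\nrm{u'}_L^2\le(\nrm u_L+\nrm v_L)^2\le\nrm u_L^2/(1-s)+\nrm v_L^2/s$. So the right side is at most $\frac s{1-s}\nrm u_L^2+\eta$.
\end{proof}

\subsection{Rooted paths and their weights}

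\begin{definition}[rooted path]
A \emph{rooted path} is a self-avoiding path $\gamma=(c_1,\dots,c_\ell)$ in the dependency graph, with $\ell\ge1$ and $c_i<c_1$ for all $i\ge2$. Its \emph{root} is $c_1$, its \emph{end} is $c_\ell$, its length is $|\gamma|=\ell$, and $\gamma_i$ is its prefix of length $i$. Its \emph{enforced set} is
\[
R(\gamma)\triangleq[c_1]\setminus\{c_1,\dots,c_\ell\}.
\]
Put $C(\gamma)\triangleq\Gamma(c_\ell)\cap R(\gamma)$. The \emph{children} of $\gamma$ are the rooted paths $\gamma b$ obtained by appending some $b\in C(\gamma)$.
\end{definition}

Thus $R((t))=[t-1]$ and $R(\gamma b)=R(\gamma)\setminus\{b\}$.

Assume Condition~\ref{cond:tree} for the rest of this section, and fix $\lambda\triangleq1+\delta/2$. With the convention $c_0=\bot$, define
\begin{equation}\label{eq:weights}
s(\gamma)\triangleq r^{(m+1-\ell)}_{c_\ell\to c_{\ell-1}}(\lambda),\qquad
K(\gamma)\triangleq\prod_{b\in C(\gamma)}\frac1{1-s(\gamma b)},\qquad
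y(\gamma)\triangleq\prod_{i=1}^{\ell-1}s(\gamma_i).
\end{equation}
There may be exponentially many rooted paths, but all the values $s(\gamma)$ come from a table of size $O(m^2D)$.

\begin{lemma}[path weights]\label{lem:weights}
The following hold for every rooted path $\gamma$ with end $a$, and for every $t\in[m]$:
\begin{enumerate}
\item[(W1)] $0<s(\gamma)\le1-\delta/4$ and $\lambda p_aK(\gamma)\le s(\gamma)$;
\item[(W2)] $Z(R'\cup\{a\})\ge(1-s(\gamma))Z(R')$ for every $R'\subseteq R(\gamma)$;
\item[(W3)] $\sum_{\gamma'}y(\gamma')Z(R(\gamma'))\le(7D/\delta)Z_{t-1}$, where $\gamma'$ ranges over the rooted paths with root $t$.
\end{enumerate}
In particular, $Z_t\ge(\delta/4)Z_{t-1}>0$.
\end{lemma}

The proof is given in Section~\ref{sec:weights}.

\subsection{The boundary inequality}\label{sec:ineq}
Let $\gamma$ be a rooted path with end $a$. Write $R=R(\gamma)$ and $C(\gamma)=\{b_1,\dots,b_d\}$. Given a boundary $L$ for $R$, define
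\begin{equation}\label{eq:Li}
L_0\triangleq L,\qquad L_i\triangleq L_{i-1}\cup V_{ab_i}\quad(1\le i\le d).
\end{equation}
Since $a\notin R$ and the formula is read-twice, these sets have the following properties.
\begin{enumerate}
\item[(B1)] Each $L_i$ is a boundary for $R$, and hence for every subset of $R$.
\item[(B2)] No variable of $L_i\setminus L_{i-1}$ belongs to $\vbl(R(\gamma b_i))$.
\item[(B3)] $L_i\cup\vbl(b_i)=L_{i-1}\cup\vbl(b_i)$.
\item[(B4)] No variable of $\vbl(a)\setminus L_d$ belongs to $\vbl(R)$.
\end{enumerate}

\begin{lemma}[boundary inequality]\label{lem:boundary}
For each $c$, let $g_c$ be a complex function of $X_{\vbl(c)}$ with $\E|g_c|^2\le\lambda p_c$. Put $u_\gamma=\prod_{c\in R(\gamma)}(1-g_c)$. For every rooted path $\gamma$ with end $a$ and every boundary $L$ for $R(\gamma)$,
\[
\nrm{u_\gamma}_{L\cup\vbl(a)}^2\le K(\gamma)\,\nrm{u_\gamma}_L^2 .
\]
\end{lemma}
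\begin{proof}
We use induction on $|R(\gamma)|$, with the sets in~\eqref{eq:Li}. Fix $i\in[d]$ and write $b=b_i$, so that $u_\gamma-u_{\gamma b}=-g_bu_{\gamma b}$. Apply Lemma~\ref{lem:delete} with (B1) and (B3), then the induction hypothesis, and then (W1):
\[
\nrm{u_\gamma-u_{\gamma b}}_{L_i}^2\le\lambda p_b\nrm{u_{\gamma b}}_{L_{i-1}\cup\vbl(b)}^2
\le\lambda p_bK(\gamma b)\nrm{u_{\gamma b}}_{L_{i-1}}^2\le s(\gamma b)\nrm{u_{\gamma b}}_{L_{i-1}}^2 .
\]
By (B2) and Lemma~\ref{lem:expose}, $\nrm{u_\gamma}_{L_i}^2\le\nrm{u_\gamma}_{L_{i-1}}^2/(1-s(\gamma b_i))$. Chaining these bounds gives $\nrm{u_\gamma}_{L_d}^2\le K(\gamma)\nrm{u_\gamma}_L^2$. This is also true when $d=0$, which covers the base case. By (B4), $\nrm{u_\gamma}_{L\cup\vbl(a)}=\nrm{u_\gamma}_{L_d}$.
\end{proof}

To analyze a Markov chain we need a version with test functions. Suppose that each rooted path $\gamma$ with a given root carries a real function $h_\gamma$ of $X_{\vbl(R(\gamma))}$. Define
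\begin{equation}\label{eq:err}
\cD(\gamma b)\triangleq\E\big[F_{R(\gamma)}(h_\gamma-h_{\gamma b})^2\big],\qquad
\err(\gamma)\triangleq\sum_{b\in C(\gamma)}\Big(s(\gamma b)\,\err(\gamma b)+\frac3\delta\,\cD(\gamma b)\Big).
\end{equation}
Let $\partial L$ be the set of constraints that contain a variable of $L$.

\begin{lemma}[robust boundary inequality]\label{lem:robust}
Put $u_\gamma=F_{R(\gamma)}h_\gamma$. For every such path $\gamma$ with end $a$ and every boundary $L$ for $R(\gamma)$,
\[
\nrm{u_\gamma}_{L\cup\vbl(a)}^2\le K(\gamma)\Big(\nrm{u_\gamma}_L^2+Z\big(R(\gamma)\setminus\partial L\big)\,\err(\gamma)\Big).
\]
\end{lemma}

The proof is given in Section~\ref{sec:robust}.

\section{The sampling algorithm}\label{sec:alg}

The input is a read-twice formula satisfying Condition~\ref{cond:tree}, together with $(p_c)$, $\delta$ and an error bound $\epsilon\in(0,1)$. The algorithm first learns rough estimates $z_t$ of the probabilities $Z_t$. We call $z_t$ \emph{accurate} if $Z_t/2\le z_t\le2Z_t$. It then runs a Markov chain from the empty assignment, and repeats until a run ends at a solution. Put
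\[
\theta\triangleq\frac{\delta^2}{256\,mD}.
\]

\begin{algorithm}[ht]
\caption{The sampling algorithm}\label{alg:main}
compute the table~\eqref{eq:rec} at $\lambda=1+\delta/2$, and set $z_0\gets1$\;
\For{$t=1,\dots,m-1$}{$z_t\gets\Est(t,\frac18,\frac{\epsilon}{3m})$\;}
\For{$j=1,\dots,\lceil\theta^{-1}\ln(3/\epsilon)\rceil$}{
  $(\gamma,x)\gets\Walk(m,\epsilon/3)$\;
  \If{$\gamma=\top$}{draw the variables outside $\vbl([m])$ from $\pi$, and \Return them together with $x$\;}}
\Return an arbitrary assignment\;
\end{algorithm}

\subsection{The \textsf{Walk} subroutine}
Fix $t\in[m]$ and positive numbers $z_0=1,z_1,\dots,z_{t-1}$. We define a tree $\cT_t$. Its nodes are the rooted paths with root at most $t$, and one further node $\top$ with $R(\top)\triangleq[t]$. Every rooted path is joined to its children. The remaining edges form the \emph{spine}
\[
(1)\;-\;(2)\;-\;\cdots\;-\;(t)\;-\;\top .
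\]
The enforced sets of adjacent nodes differ in exactly one constraint, and every node has at most $D+2\le3D$ neighbors. The nodes have weights
\[
w(\gamma)\triangleq\frac{y(\gamma)}{z_{i-1}}\quad\text{if $\gamma$ has root $i$},\qquad w(\top)\triangleq\frac1{z_{t-1}} .
\]

A \emph{state} is a pair $(\gamma,x)$, where $\gamma$ is a node and $x$ is an assignment of $\vbl(R(\gamma))$ that satisfies all constraints in $R(\gamma)$. The node $(1)$ has an empty enforced set, so it carries a single state, which we call $o$.

\begin{algorithm}[ht]
\caption{$\Walk(t,\xi)$}\label{alg:walk}
$(\gamma,x)\gets o$\;
\For{$\tau\triangleq\lceil2^{18}m^3D^3\delta^{-5}\xi^{-2}\rceil$ steps}{
  propose each neighbor $\gamma'$ of $\gamma$ in $\cT_t$ with probability $\frac1{6D}$; with the remaining probability, skip this step\;
  form an assignment $x'$ of $\vbl(R(\gamma'))$ by copying $x$ where it is defined and drawing the missing variables from $\pi$\;
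  \If{$x'$ satisfies $R(\gamma')$}{with probability $\min\{1,w(\gamma')/w(\gamma)\}$, set $(\gamma,x)\gets(\gamma',x')$\;}}
\Return $(\gamma,x)$\;
\end{algorithm}

A variable is forgotten when no enforced constraint contains it, and is drawn afresh when it is needed again. The tree is never constructed explicitly. Each step evaluates at most one constraint and takes time polynomial in $n$ and $m$.

\subsection{The \textsf{Estimate} subroutine}
The call $\Est(t,\xi,\zeta)$ makes $\lceil3\theta^{-1}\xi^{-2}\ln(4/\zeta)\rceil$ independent calls to $\Walk(t,\xi)$. Let $N_\top$ of them end at the node $\top$, and let $N_o$ of them end at the state $o$. It returns $z_{t-1}N_\top/N_o$ if both counts are positive, and $z_{t-1}$ otherwise.

\section{Proofs of the main results}\label{sec:main}

\subsection{Sampling and randomized counting}
We prove the following general statement.

\begin{theorem}\label{thm:general}
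Under Condition~\ref{cond:tree}, the output of Algorithm~\ref{alg:main} is $\epsilon$-close to $\mu$ in total variation distance. Moreover, $Z$ can be estimated within a factor $1\pm\epsilon$ with probability at least $3/4$. Each task takes $O\big(m^5D^4\delta^{-7}\epsilon^{-2}\log(2m/\epsilon)\big)$ steps of the Markov chain.
\end{theorem}

By Proposition~\ref{prop:tree}, this implies Theorems~\ref{thm:main}, \ref{thm:asym} and~\ref{thm:count}. In the symmetric case take $p_c=p^*(D)$ and $\delta=1/(4m^2)$. In the asymmetric case define $p_c$ by equality in~\eqref{eq:asym}, and take $D=\max\{2,m\}$.

The proof rests on the next lemma, which is proved in Section~\ref{sec:conv}.

\begin{lemma}\label{lem:walk}
Assume Condition~\ref{cond:tree}. Let $z_0=1,z_1,\dots,z_{t-1}$ be accurate, and let $0<\xi\le1/2$. Let $\alpha$ and $\beta$ be the probabilities that $\Walk(t,\xi)$ ends at the state $o$ and at the node $\top$, respectively. Then:
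\begin{enumerate}
\item $\alpha\ge\theta$ and $\beta\ge\theta$;
\item $z_{t-1}\beta/\alpha\in(1\pm\xi)Z_t$;
\item conditioned on ending at $\top$, the assignment is $\xi$-close to $\mu_t$ in total variation distance.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that $z_0,\dots,z_{t-1}$ are accurate and $\xi\le1/8$. By Lemma~\ref{lem:walk}(1) and the Chernoff bound, with probability at least $1-\zeta$ both counts in $\Est(t,\xi,\zeta)$ are within a factor $1\pm\xi$ of their means. By Lemma~\ref{lem:walk}(2), the returned value divided by $Z_t$ then lies in
\begin{equation}\label{eq:est}
\Big[\frac{(1-\xi)^2}{1+\xi},\ \frac{(1+\xi)^2}{1-\xi}\Big]\subseteq[1-4\xi,\,1+4\xi].
\end{equation}
In particular, the returned value is accurate. A union bound shows that all the estimates in Algorithm~\ref{alg:main} are accurate with probability at least $1-\epsilon/3$.

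Condition on accurate estimates. Each walk in the second loop ends at $\top$ with probability at least $\theta$, so they all fail with probability at most $\epsilon/3$. By Lemma~\ref{lem:walk}(3), the first successful walk returns an assignment that is $\epsilon/3$-close to $\mu_m$. Under $\mu$, the variables outside $\vbl([m])$ are independent of the others and have their original distributions. The total error is therefore at most $\epsilon$.

To count, run the first loop with failure parameter $1/(8m)$ in each call, and return $\Est(m,\epsilon/8,1/8)$. By~\eqref{eq:est}, the result lies in $(1\pm\epsilon)Z$ with probability at least $3/4$.

In either task the first loop makes $O(m\theta^{-1}\log(2m/\epsilon))$ walks of length $O(m^3D^3\delta^{-5})$. The sampler then makes $O(\theta^{-1}\log(3/\epsilon))$ walks of length $O(m^3D^3\delta^{-5}\epsilon^{-2})$, which gives the stated bound for sampling.

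For counting, the final call as just described uses $O(\theta^{-1}\epsilon^{-2})$ such walks, for a total of $O(m^4D^4\delta^{-7}\epsilon^{-4})$ steps. This already proves Theorem~\ref{thm:count}. To obtain the stated dependence on $\epsilon$, replace the final call by the estimator of Lemma~\ref{lem:excursion} below.
\end{proof}

\subsection{Zero-freeness and deterministic counting}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
By increasing the $p_c$ within the hypothesis, we may assume that they are positive. By Proposition~\ref{prop:tree}, Condition~\ref{cond:tree} holds with some slack $\delta$, which in the second assertion is the given $\delta$. For $S\subseteq[m]$ let
\[
P_S(z)\triangleq\E\prod_{c\in S}(1-zg_c).
\]
Fix $z$ with $|z|\le\rho\triangleq\sqrt\lambda$, and let $u=\prod_{c<t}(1-zg_c)$. Apply Lemma~\ref{lem:delete} with $R=[t]$ and $L=\emptyset$, and then Lemma~\ref{lem:boundary} to the functions $zg_c$:
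\[
|\E[zg_tu]|^2\le\lambda p_t\nrm u_{\vbl(t)}^2\le\lambda p_tK((t))\,|\E u|^2\le s((t))\,|\E u|^2 .
\]
Hence $|P_{[t]}(z)|\ge\big(1-\sqrt{s((t))}\big)|P_{[t-1]}(z)|$. By induction on $t$, the polynomial $P_{[m]}$ has no zero in the disc $|z|\le\rho$. Taking $z=1$ proves the first assertion.

For the algorithm we use Barvinok's interpolation method~\cite{Bar16}, computing the coefficients from connected sets in the manner of Patel and Regts~\cite{PR17}. The polynomial $P_{[m]}$ has constant term $1$ and at most $m$ roots, all of modulus greater than $\rho$. So truncating the Taylor series of $\log P_{[m]}$ after degree $\ell$ changes its value at $z=1$ by at most $m\rho^{-\ell}/(\rho-1)$. This is at most $\epsilon/2$ for some $\ell=O(\delta^{-1}\log(2m/(\delta\epsilon)))$.

By M\"obius inversion,
\[
\log P_{[m]}=\sum_{S\subseteq[m]}\phi_S,\qquad\text{where}\quad\phi_S\triangleq\sum_{T\subseteq S}(-1)^{|S\setminus T|}\log P_T .
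\]
If each $g_c$ is given its own formal variable $z_c$, then $\phi_S$ collects the monomials that involve exactly the variables indexed by $S$. Thus $\phi_S$ is divisible by $z^{|S|}$. Also $\phi_S=0$ if $S$ is disconnected in the dependency graph, since $\log P_S$ is a sum over the components of $S$. The connected sets of size at most $\ell$ can be listed in time $\mathrm{poly}(m)(\mathrm ek)^{O(\ell)}$~\cite{PR17}, because a read-twice function with at most $k$ variables has at most $k$ neighbors. For each such set, the first $\ell$ coefficients of $\phi_S$ can be computed by enumeration in time $q^{O(k\ell)}$. Exponentiating the truncated series gives the estimate.
\end{proof}

\section{Weight construction}\label{sec:weights}

In this section we prove Proposition~\ref{prop:tree} and Lemma~\ref{lem:weights}. As long as its values stay below $1$, the recursion~\eqref{eq:rec} is monotone in the products $\lambda p_c$.

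\begin{proof}[Proof of Proposition~\ref{prop:tree}]
In case (1), induction on $j$ gives $r^{(j)}_{b\to a}(1+\delta)\le x_b<1$.

In case (2), we claim that for $a\ne\bot$ and $0\le j\le m$,
\[
r^{(j)}_{b\to a}(1+\delta)\le\frac{1-\kappa_j}D,\qquad\text{where }\kappa_j\triangleq\frac1{2j+1}.
\]
This holds for $j=0$. If it holds for some $j<m$, then Bernoulli's inequality gives
\[
r^{(j+1)}_{b\to a}(1+\delta)\le\frac{(1+\delta)\,p^*(D)}{\big(1-\frac{1-\kappa_j}D\big)^{D-1}}
=\frac{1+\delta}{D\big(1+\frac{\kappa_j}{D-1}\big)^{D-1}}\le\frac{1+\delta}{D(1+\kappa_j)} .
\]
The claim for $j+1$ follows because
\[
(1+\kappa_j)(1-\kappa_{j+1})=\frac{(2j+2)^2}{(2j+2)^2-1}\ge1+\frac1{4m^2}=1+\delta .
\]
For $a=\bot$ the product has at most one more factor, which is less than $D/(D-1)$. The value is then less than $1/(D-1)\le1$.

Case (3) follows from case (2) by monotonicity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
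Consider any of the functions $r=r^{(j)}_{b\to a}$ with $1\le j\le m$ on the interval $[0,1+\delta]$. By induction on $j$, it is smooth, nonnegative, nondecreasing and convex. Indeed, these properties are preserved by products and by $r\mapsto1/(1-r)$. It is also clear from~\eqref{eq:rec} that $r(x)/x$ is positive and nondecreasing for $x>0$.

\emph{Proof of (W1).} We have
\[
0<r(\lambda)\le\frac{\lambda}{1+\delta}\,r(1+\delta)\le\frac{1+\delta/2}{1+\delta}\le1-\frac\delta4 .
\]
The product in~\eqref{eq:rec} that defines $s(\gamma)$ contains the factor $1/(1-s(\gamma b))$ for every $b\in C(\gamma)$, and its other factors are at least $1$. Hence $s(\gamma)\ge\lambda p_aK(\gamma)$.

\emph{Proof of (W2).} This is the classical LLL argument, by induction on $|R(\gamma)|$. Write $\Gamma(a)\cap R'=\{b_1,\dots,b_d\}$ and $R_i=R'\setminus\{b_1,\dots,b_i\}$. Since $R_i\subseteq R(\gamma b_i)$, the induction hypothesis gives $Z(R_{i-1})\ge(1-s(\gamma b_i))Z(R_i)$. So $Z(R_d)\le K(\gamma)Z(R')$. The functions $f_a$ and $F_{R_d}$ are independent, and therefore
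\[
Z(R')-Z(R'\cup\{a\})=\E[f_aF_{R'}]\le p_aZ(R_d)\le s(\gamma)Z(R').
\]
Taking $\gamma=(t)$ and $R'=[t-1]$ gives $Z_t\ge(\delta/4)Z_{t-1}$.

\emph{Proof of (W3).} Define
\[
\sigma(\gamma)\triangleq s(\gamma_1)\prod_{i=2}^{|\gamma|}\frac{s(\gamma_i)}{1-s(\gamma_i)} .
\]
We first show that
\begin{equation}\label{eq:sigma}
\sum_{\gamma\text{ with root }t}\sigma(\gamma)\le\frac3\delta .
\end{equation}
If $r$ is the function with $s(\gamma)=r(\lambda)$ in~\eqref{eq:weights}, put $T(\gamma)=\lambda r'(\lambda)$. Differentiating~\eqref{eq:rec} and dropping nonnegative terms gives
\[
T(\gamma)\ge s(\gamma)\Big(1+\sum_{b\in C(\gamma)}\frac{T(\gamma b)}{1-s(\gamma b)}\Big).
\]
Iterating, the sum in~\eqref{eq:sigma} is at most $T((t))$. By convexity, $(\delta/2)\,r'(\lambda)\le r(1+\delta)<1$. Hence $T((t))\le2\lambda/\delta\le3/\delta$, which proves~\eqref{eq:sigma}.

Now let $\gamma b$ have root $t$. Applying (W2) to each of its prefixes of length at least two, we get
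\[
y(\gamma b)\,\frac{Z(R(\gamma b))}{Z_{t-1}}\le\frac{\sigma(\gamma)}{1-s(\gamma b)}=\sigma(\gamma)+\sigma(\gamma b).
\]
Each path has at most $D$ children, and the path $(t)$ contributes $Z_{t-1}$ to the sum in (W3). That sum is therefore at most $\big(1+3(D+1)/\delta\big)Z_{t-1}\le(7D/\delta)Z_{t-1}$.
\end{proof}

\begin{remark}\label{rem:round}
When computing the table, we may round each entry upward by a factor of at most $1+\delta/6$ as soon as it is produced. The inequality $\lambda p_aK(\gamma)\le s(\gamma)$ still holds, and the rounded entries are at most the exact entries at $1+3\delta/4$. Since $\sigma$ is monotone in $s$, Lemma~\ref{lem:weights} holds with different absolute constants. So numbers of polynomial bit length suffice.
\end{remark}

\section{Analysis of the robust boundary inequality}\label{sec:robust}

\begin{proof}[Proof of Lemma~\ref{lem:robust}]
We use induction on $|R(\gamma)|$, with the notation of Section~\ref{sec:ineq}. Put
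\[
s_i=s(\gamma b_i),\qquad B_i=Z(R\setminus\partial L_i),\qquad
e_i=s_i\,\err(\gamma b_i)+\frac3\delta\,\cD(\gamma b_i),
\]
so that $\err(\gamma)=\sum_{i=1}^de_i$. Since $\partial V_{ab_i}=\{a,b_i\}$, we have
\begin{equation}\label{eq:sets}
R\setminus\partial L_i=R(\gamma b_i)\setminus\partial L_{i-1}.
\end{equation}
The set $R\setminus\partial L_{i-1}$ is either this set or this set with $b_i$ added. Thus (W2), applied to $\gamma b_i$, gives
\begin{equation}\label{eq:B}
B_i\le\frac{B_{i-1}}{1-s_i}.
\end{equation}

Fix $i\in[d]$ and write $b=b_i$. As $(1-f_b)u_{\gamma b}=F_Rh_{\gamma b}$, we have
\begin{equation}\label{eq:split}
u_\gamma-u_{\gamma b}=-f_bu_{\gamma b}+F_R(h_\gamma-h_{\gamma b}).
\end{equation}
For the first term, use Lemma~\ref{lem:delete} with (B1) and (B3), noting that $\E f_b^2\le p_b$. Then use the induction hypothesis for $\gamma b$ and $L_{i-1}$, together with~\eqref{eq:sets}:
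\begin{equation}\label{eq:first}
\nrm{f_bu_{\gamma b}}_{L_i}^2\le p_b\nrm{u_{\gamma b}}_{L_{i-1}\cup\vbl(b)}^2
\le p_bK(\gamma b)\Big(\nrm{u_{\gamma b}}_{L_{i-1}}^2+B_i\,\err(\gamma b)\Big).
\end{equation}
For the second term, note that $\E_{L_i}F_R\le\E_{L_i}F_{R\setminus\partial L_i}=B_i$ pointwise. By the conditional Cauchy--Schwarz inequality,
\begin{equation}\label{eq:second}
\nrm{F_R(h_\gamma-h_{\gamma b})}_{L_i}^2
\le\E\Big[\E_{L_i}F_R\cdot\E_{L_i}\big[F_R(h_\gamma-h_{\gamma b})^2\big]\Big]\le B_i\,\cD(\gamma b).
\end{equation}

For real $x,x'$ we have $(x+x')^2\le\lambda x^2+\frac\lambda{\lambda-1}x'^2$, and $\frac\lambda{\lambda-1}\le\frac3\delta$. Combining this with~\eqref{eq:split}--\eqref{eq:second} and (W1) yields
\[
\nrm{u_\gamma-u_{\gamma b}}_{L_i}^2\le s_i\nrm{u_{\gamma b}}_{L_{i-1}}^2+B_ie_i .
\]
By (B2) and Lemma~\ref{lem:expose},
\[
\nrm{u_\gamma}_{L_i}^2\le\frac{\nrm{u_\gamma}_{L_{i-1}}^2}{1-s_i}+B_ie_i .
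\]
Iterating over $i$ and using~\eqref{eq:B}, we obtain
\[
\nrm{u_\gamma}_{L_d}^2\le K(\gamma)\nrm{u_\gamma}_L^2+\sum_{i=1}^dB_ie_i\prod_{j>i}\frac1{1-s_j}
\le K(\gamma)\Big(\nrm{u_\gamma}_L^2+B_0\,\err(\gamma)\Big).
\]
This also holds when $d=0$. By (B4), the left side equals $\nrm{u_\gamma}_{L\cup\vbl(a)}^2$.
\end{proof}

\section{Proof of convergence}\label{sec:conv}

In this section we prove Lemma~\ref{lem:walk}. We assume Condition~\ref{cond:tree}, fix $t$, and assume that $z_0=1,z_1,\dots,z_{t-1}$ are accurate. Let $P$ be the transition matrix of one step of Algorithm~\ref{alg:walk}.

\subsection{The stationary distribution}
Define
\[
W\triangleq\sum_{\gamma\in\cT_t}w(\gamma)Z(R(\gamma)),\qquad\omega(\gamma,x)\triangleq\frac{w(\gamma)\pi(x)}W .
\]
Then $\omega$ is a distribution on the states, and $\omega(o)=1/W$. By (W3) and accuracy, the paths with any one root contribute at most $14D/\delta$ to $W$. The node $\top$ contributes at most $2$. Hence
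\begin{equation}\label{eq:W}
W\le16\,mD/\delta .
\end{equation}

Consider an edge $\{\gamma,\gamma'\}$ of $\cT_t$ with $R(\gamma')\subset R(\gamma)$. The transitions along this edge are between a state $(\gamma,x)$ and the state $(\gamma',x')$ in which $x'$ is the restriction of $x$. For such a pair,
\[
\omega(\gamma,x)P\big((\gamma,x),(\gamma',x')\big)=\frac{\min\{w(\gamma),w(\gamma')\}\,\pi(x)}{6DW}
=\omega(\gamma',x')P\big((\gamma',x'),(\gamma,x)\big).
\]
So $P$ is reversible with respect to $\omega$. It is lazy because each node has at most $3D$ neighbors.

For a real function $h$ on the states, write $h_\gamma=h(\gamma,\cdot)$, extended by zero to the assignments that violate $R(\gamma)$. Then $\cE(h)=H(h)/(6DW)$, where
\begin{equation}\label{eq:H}
H(h)\triangleq\sum_{\text{edges }\{\gamma,\gamma'\}}\min\{w(\gamma),w(\gamma')\}\;
\E\big[F_{R(\gamma)\cup R(\gamma')}(h_\gamma-h_{\gamma'})^2\big].
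\end{equation}

\subsection{An energy bound along the spine}

\begin{lemma}\label{lem:energy}
Every real function $h$ on the states satisfies
\[
\big(\mu_t(h_\top)-h(o)\big)^2\le\frac{192\,m}{\delta^3}\,H(h),
\]
where $\mu_t(h_\top)$ denotes the mean of $h_\top$ under $\mu_t$.
\end{lemma}
\begin{proof}
In this proof write $(t+1)$ for $\top$. Let $M_i=\mu_i(h_{(i+1)})$ for $0\le i\le t$, so that $M_0=h(o)$. Let $H_i$ be the part of the sum~\eqref{eq:H} that comes from the spine edge $\{(i),(i+1)\}$ and from the edges between paths with root $i$. Then $H(h)=\sum_{i=1}^tH_i$. By Cauchy--Schwarz it suffices to show that
\begin{equation}\label{eq:step}
(M_i-M_{i-1})^2\le\frac{192}{\delta^3}\,H_i .
\end{equation}

Neither side changes when a constant is added to $h$, so assume $M_{i-1}=0$. The function $u=F_{[i-1]}h_{(i)}$ then has $\E u=0$, and
\begin{equation}\label{eq:Mi}
Z_iM_i=\E\big[F_{[i]}(h_{(i+1)}-h_{(i)})\big]-\E[f_iu].
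\end{equation}
Put
\[
A\triangleq\E\big[F_{[i]}(h_{(i+1)}-h_{(i)})^2\big],\qquad
A'\triangleq\sum_{\gamma\text{ with root }i,\ |\gamma|\ge2}y(\gamma)\,\cD(\gamma).
\]
The square of the first term in~\eqref{eq:Mi} is at most $Z_iA$. For the second term, apply Lemma~\ref{lem:delete} and then Lemma~\ref{lem:robust}, both with $L=\emptyset$. Since $\nrm u_\emptyset=0$,
\[
\E[f_iu]^2\le p_i\nrm u_{\vbl(i)}^2\le p_iK((i))\,Z_{i-1}\,\err((i))
\le Z_{i-1}\,s((i))\,\err((i))=\frac3\delta\,Z_{i-1}A'.
\]
The last equality is obtained by unfolding~\eqref{eq:err}. Using $Z_i\ge(\delta/4)Z_{i-1}$, we get
\[
M_i^2\le\frac{2A}{Z_i}+\frac{6Z_{i-1}A'}{\delta Z_i^2}\le\frac{96}{\delta^3}\cdot\frac{A+A'}{Z_{i-1}} .
\]

By accuracy and $Z_i\le Z_{i-1}$, both ends of the spine edge have weight at least $1/(2Z_{i-1})$. On the edge between a path $\gamma$ with root $i$ and its parent, the smaller weight is $w(\gamma)\ge y(\gamma)/(2Z_{i-1})$. Hence $H_i\ge(A+A')/(2Z_{i-1})$, and~\eqref{eq:step} follows.
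\end{proof}

\subsection{Proof of Lemma~\ref{lem:walk}}
Let $\psi=P^\tau(o,\cdot)/\omega$, and take $h=|\psi-\psi(o)|$. Then $h(o)=0$, and Lemma~\ref{lem:spectral} gives
\[
H(h)\le H(\psi)=6DW\cE(\psi)\le3DW^2/\tau .
\]
By Lemma~\ref{lem:energy}, inequality~\eqref{eq:W} and the choice of $\tau$,
\[
\mu_t(h_\top)^2\le\frac{576\,mDW^2}{\delta^3\tau}\le\frac{576\cdot256\,m^3D^3}{\delta^5\tau}\le\xi^2 .
\]
Put $\chi(x)=\psi(\top,x)/\psi(o)$. Since $\psi(o)\ge1$, we conclude that
\begin{equation}\label{eq:chi}
\mu_t(|\chi-1|)\le\xi .
\end{equation}

Now $\alpha=\psi(o)/W\ge1/W\ge\theta$. For every state $(\top,x)$,
\[
P^\tau\big(o,(\top,x)\big)=\psi(\top,x)\,\frac{\pi(x)}{z_{t-1}W}=\alpha\,\frac{Z_t}{z_{t-1}}\,\chi(x)\,\mu_t(x).
\]
Summing over $x$ gives $z_{t-1}\beta/\alpha=Z_t\,\mu_t(\chi)$. With~\eqref{eq:chi}, this proves part (2). Since $Z_t/z_{t-1}\ge\delta/8$ and $\mu_t(\chi)\ge1/2$, it also gives $\beta\ge\delta/(16W)\ge\theta$, which completes part (1).

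Finally, the conditional law at $\top$ has density $\chi/\mu_t(\chi)$ with respect to $\mu_t$. Its total variation distance from $\mu_t$ is at most
\[
\frac12\,\mu_t\Big(\Big|\frac{\chi}{\mu_t(\chi)}-\chi\Big|\Big)+\frac12\,\mu_t(|\chi-1|)
=\frac12\,|1-\mu_t(\chi)|+\frac12\,\mu_t(|\chi-1|)\le\xi .
\]
This proves part (3).\qed

\subsection{Counting by excursions}
An \emph{excursion} is a run of the chain from $o$ until its first return to $o$. Excursions give an unbiased estimator of $Z_t$, which improves the dependence on $\epsilon$.

\begin{lemma}\label{lem:excursion}
Given accurate $z_0,\dots,z_{t-1}$, one can estimate $Z_t$ within a factor $1\pm\epsilon$, with probability at least $7/8$, in $O(m^3D^3\delta^{-5}\epsilon^{-2})$ steps of the chain.
\end{lemma}
\begin{proof}
We use standard facts about Green functions of reversible chains~\cite[Chapters~1 and~9]{LP17}. The chain is irreducible. To see this, let $h$ be the indicator of a communicating class that does not contain $o$, so that $H(h)=0$. By~\eqref{eq:step}, $h$ vanishes on the spine. If the class meets a node $\gamma b$ but not its parent $\gamma$, then $u=F_{R(\gamma b)}h_{\gamma b}$ satisfies $\E u=\E[f_bu]>0$. But Lemmas~\ref{lem:delete} and~\ref{lem:robust} give $\E[f_bu]^2\le s(\gamma b)(\E u)^2$, a contradiction.

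Let $S$ be the set of states at $\top$, and let $Y$ be the number of visits to $S$ in one excursion. The mean of $Y$ is $\omega(S)/\omega(o)=Z_t/z_{t-1}$, and the mean length of an excursion is $W$. Let $\varphi(v)$ be the expected number of visits to $S$ before hitting $o$, for the chain started at $v$. Then $\varphi(o)=0$, and $(I-P)\varphi$ equals the indicator of $S$ away from $o$. Hence $\cE(\varphi)=\omega(S)\mu_t(\varphi_\top)$. By Lemma~\ref{lem:energy},
\[
\mu_t(\varphi_\top)\le1152\,mD\,\delta^{-3}\,W\omega(S).
\]
Counting ordered pairs of visits with the Markov property, the second moment of $Y$ is at most $2W\omega(S)\mu_t(\varphi_\top)$. Since the mean of $Y$ is $W\omega(S)$, the second moment is $O(mD\delta^{-3})$ times the squared mean.

By Chebyshev's inequality, the average of $z_{t-1}Y$ over $O(mD\delta^{-3}\epsilon^{-2})$ excursions lies in $(1\pm\epsilon)Z_t$ with probability at least $15/16$. Abort if the number of steps exceeds $16$ times the bound on its mean given by~\eqref{eq:W}. This happens with probability at most $1/16$, and the number of steps is then within the stated bound.
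\end{proof}

\section{Hardness beyond Shearer's bound}\label{sec:hard}

We prove Theorem~\ref{thm:hard}. The gadget is the familiar tree construction showing that Shearer's bound is tight~\cite{She85}, in its variable form~\cite{HLLWX17}. Deriving hardness from a forcing gadget just above a satisfiability threshold is an idea of Kratochv\'il, Savick\'y and Tuza~\cite{KST93}.

Fix $D\ge3$ and $p^*(D)<p\le1$. Let $\eta=p-p^*(D)$ and $q=\lceil2/\eta\rceil$, so that $2/q\le p$. All variables are uniform on $[q]$.

\subsection{A forcing gadget}
Define multiples of $1/q$ by
\[
a_0=1,\qquad a_{j+1}=\max\Big\{\frac1q,\ \frac1q\Big\lceil q\Big(1-\frac p{a_j^{D-1}}\Big)\Big\rceil\Big\}.
\]
For $0<a\le1$ we have $a^{D-1}(1-a)\le p^*(D)$, and hence $1-p/a^{D-1}\le a-\eta$. As $1/q\le\eta/2$, it follows that $a_{j+1}\le\max\{1/q,\,a_j-\eta/2\}$. Therefore $a_q=1/q$.

We construct formulas $G_j$, each with a distinguished \emph{output} variable. The formula $G_0$ is a single unconstrained variable. The formula $G_{j+1}$ consists of $D-1$ disjoint copies of $G_j$, a new output variable, and one new constraint. This constraint is violated exactly when the $D-1$ old outputs are all at most $qa_j$ and the new output exceeds $qa_{j+1}$. Its violation probability is $a_j^{D-1}(1-a_{j+1})\le p$.

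By induction, the output values that extend to a solution of $G_j$ are exactly $1,\dots,qa_j$. So $G_q$ is satisfiable, and its output equals $1$ in every solution. It has constant size, its dependency graph is a tree, and its output occurs in a single constraint, which has $D-1$ neighbors.

\subsection{The reduction}
Satisfiability is NP-complete for CNF formulas in which every clause has at most three distinct variables and every variable occurs at most three times~\cite{Tov84}. Take such a formula, and let the values $1$ and $2$ represent true and false.

For each occurrence of a Boolean variable $v$ in a clause $C$, create variables $Y_{v,C}$ and $Y'_{v,C}$, and a copy of $G_q$ with output $O_{v,C}$. Add the following constraints.
\begin{itemize}
\item For each occurrence, a constraint that is violated when $O_{v,C}=1$ and the pair $(Y_{v,C},Y'_{v,C})$ is neither $(1,1)$ nor $(2,2)$.
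\item For each $v$, a constraint that is violated when its variables $Y_{v,C}$ all lie in $\{1,2\}$ and are not all equal.
\item For each $C$, a constraint that is violated when its variables $Y'_{v,C}$ all lie in $\{1,2\}$ and represent an assignment falsifying $C$.
\end{itemize}
Each of these has violation probability at most $2/q\le p$. The dependency graph is obtained from the incidence graph of the CNF formula by subdividing each edge and attaching a tree to each subdivision vertex. It is bipartite and has maximum degree at most $D$.

The gadgets force $O_{v,C}=1$, and hence $Y_{v,C}=Y'_{v,C}\in\{1,2\}$. The new instance is therefore satisfiable if and only if the CNF formula is. This proves NP-hardness.

A sampler with error at most $1/2$ would find a solution of each satisfiable instance with probability at least $1/2$, giving $\mathrm{NP}=\mathrm{RP}$. An FPRAS would distinguish $Z=0$ from $Z>0$, giving $\mathrm{NP}\subseteq\mathrm{BPP}$ and hence the same conclusion.\qed

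\end{document}
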